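\documentclass{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ve}{\varepsilon}
\newcommand{\step}[1]{\par\vspace{2mm}\underline{#1}.\par\vspace{1mm}}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title{Liouville structures on almost complex manifolds and the topology of convex hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

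\begin{abstract}
We prove that every compact connected almost complex manifold of dimension at least six with nonempty boundary is a Liouville domain, and hence is the positive region of a convex hypersurface. The same holds for cobordisms with an arbitrary contact structure on the negative end. Thus the index bound which governs Weinstein domains and Morse-Smale characteristic foliations has no counterpart for general convex hypersurfaces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A closed convex hypersurface $\Sigma^{2n}$ in a contact manifold is the union of two Liouville domains $R_+$ and $R_-$. This decomposition goes back to Giroux \cite{Giroux}, and it underlies the higher dimensional theory of Honda and Huang \cite{HH}. Breen \cite{Breen} proved that a closed hypersurface is convex whenever its characteristic foliation is Morse-Smale. His key step is an index bound: the stable manifold of a positive hyperbolic closed orbit, like that of a positive zero, has dimension at most $n$. So in the Morse-Smale case $R_\pm$ have no cohomology above the middle dimension. For $n\geq 2$, however, characteristic foliations can be robustly far from Morse-Smale \cite{Chaidez}. In this paper we determine, for $n\geq 3$, which manifolds occur as $R_\pm$ when nothing is assumed about the dynamics. This is the existence problem for the following structures.

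\begin{definition}
A \textbf{Liouville cobordism} is a compact cobordism $W$ from $\partial_-W$ to $\partial_+W$ with a $1$-form $\lambda$ such that $d\lambda$ is symplectic, and the vector field $Z$ given by $i_Zd\lambda=\lambda$ points inward along $\partial_-W$ and outward along $\partial_+W$. It is a \textbf{Liouville domain} if $\partial_-W=\emptyset$.
\end{definition}

Such a $W$ is almost complex, and $\partial_+W\neq\emptyset$ by Stokes' theorem. There are two general existence theorems in dimension $2n\geq 6$. Eliashberg \cite{Eliashberg} treats cobordisms whose handles have index at most $n$. Eliashberg and Murphy \cite{EM} allow all indices, but require an overtwisted negative end, so their theorem produces no domains. The first Liouville domains with homology above the middle dimension were found by McDuff \cite{McDuff}. Further ones come from homogeneous spaces, Anosov flows and foliations \cite{Geiges2,Mitsumatsu,MNW,Massoni}, and from these by products and handle attachments \cite{EG,BGMZ}. We show that the two obvious conditions are sufficient.

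\begin{theorem}\label{main}
Let $W$ be a compact connected cobordism of dimension $2n\geq 6$ with $\partial_+W\neq\emptyset$. Let $\xi$ be a contact structure on the possibly empty manifold $\partial_-W$. Let $J$ be an almost complex structure on $W$ which near $\partial_-W$ is compatible with the symplectization of $\xi$. Then $W$ is a Liouville cobordism with negative end $(\partial_-W,\xi)$. Its almost complex structure can be chosen homotopic to $J$, relative to $\partial_-W$, over the $(2n-2)$-skeleton.
\end{theorem}

\begin{remark}
The theorem is false in dimension four, since some oriented $3$-manifolds have no symplectic filling \cite{Lisca}. The contact structure on $\partial_+W$ cannot be prescribed; for instance, every Liouville filling of the standard sphere is a ball \cite{McDuff}.
\end{remark}

\begin{remark}
All Chern classes are prescribed in Theorem \ref{main}. If $H^{2n-1}(W,\partial_-W;\Z)=0$, then by obstruction theory so is the whole homotopy class of $J$. In general we do not control the remaining difference class in degree $2n-1$.
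\end{remark}

The proof uses Liouville forms with \emph{poles}. Near a codimension two submanifold $D$ with neighborhood $D\times D^2$, such a form is $\lambda_D+(r^2-\tau)\,d\theta$, so that $Z$ flows into $D$. We first use open books to build handles of index $2n-2$ and $2n-1$ with poles. We then remove each pole by replacing its normal disk with a surface of large genus. Finally, we let this surface vary over $D$ in a suitably twisted family. The twisting ensures that the added topology can be undone by handles of smaller index, so that an induction on the index closes up.

\begin{remark}
Several of these ingredients have precedents. Adding genus along a binding is the passage to a spinal open book \cite{LVW}. Our use of Poisson brackets to gain positivity resembles Bourgeois' construction \cite{Bourgeois}, and the duality argument in Lemma \ref{brackets} follows the pattern of \cite{Sullivan}. The family of surfaces in Lemma \ref{surfaces} is suggested by twist-spinning \cite{Zeeman}. The handle of index $2n-2$ involves a form of Avdek's gluing along Liouville hypersurfaces \cite{Avdek}.
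\end{remark}

We give two applications.

\begin{corollary}\label{convexcor}
A compact connected manifold $W$ of dimension $2n\geq 6$ with nonempty boundary is the positive region of a closed convex hypersurface $\Sigma$ if and only if it is almost complex. If $H^k(W;\Z)\neq 0$ for some $k>n$, then no hypersurface sufficiently $C^1$-close to $\Sigma$ has Morse-Smale characteristic foliation.
\end{corollary}

\begin{corollary}\label{examples}
Let $n\geq 3$.
\begin{enumerate}[(a)]
\item For every closed almost contact manifold $Y^{2n-1}$, the product $Y\times[0,1]$ is a Liouville domain. In particular, so is $S^{2n-1}\times[0,1]$.
\item Every closed connected almost complex $2n$-manifold becomes a Liouville domain when any positive number of disjoint balls is removed.
\item Every finitely presented group is the fundamental group of a Liouville domain with boundary diffeomorphic to $S^{2n-1}$.
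\end{enumerate}
\end{corollary}

In Section \ref{background} we state the results that we quote and define Liouville forms with poles. We prove Theorem \ref{main} in Section \ref{proof} and the corollaries in Section \ref{applications}.

\section{Background material}\label{background}

All contact structures are co-oriented. For standard facts we refer to \cite{Geiges,CE}.

A \textbf{Liouville handle} is a compact exact symplectic manifold with corners such that $Z$ points inward along one face, the \textbf{negative face}, and outward along the others. It can be attached to a Liouville cobordism along any contact embedding of the negative face into the positive end. To do so, multiply the form on the handle by a large constant and insert a piece of the symplectization.

A corner between two faces which $Z$ crosses in the same direction will be rounded without comment, by smoothing the maximum or minimum of two defining functions. We write $\max_\delta(a,b)$ for a smooth function with values between $\max(a,b)$ and $\max(a,b)+\delta$, which equals $\max(a,b)$ when $|a-b|\geq\delta$, and whose partial derivatives are nonnegative with sum $1$.

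\subsection{Formal data and existence theorems}

A \textbf{U-structure} is a complex structure on the stable tangent bundle. The map $SO(2n)/U(n)\to SO/U$ is $(2n-1)$-connected. Hence a U-structure on a $2n$-manifold comes from an almost complex structure over the $(2n-1)$-skeleton, which is unique up to homotopy over the $(2n-2)$-skeleton. The same is true relative to a subcomplex. Two U-structures inducing the same orientation differ by a map to $SO/U$. The groups $\pi_1,\pi_2,\pi_3$ of this space are $0,\Z,0$, and a generator of $\pi_2$ changes $c_1$ by $\pm2$. Homotopies of U-structures on a cobordism are always relative to its negative end.

\begin{theorem}\label{quoted}\leavevmode
\begin{enumerate}[(a)]
\item \cite{Eliashberg,CE} An almost complex cobordism of dimension $2n\geq6$ with handles of index at most $n$ has a Weinstein structure in the given homotopy class, with any compatible contact structure on its negative end.
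\item \cite{BEM} An almost contact structure on a connected manifold, which is contact near a proper closed subset, is homotopic relative to that subset to an overtwisted contact structure.
\item \cite[Theorem 1.1]{EM} A connected almost symplectic cobordism of dimension at least $4$ between nonempty overtwisted contact manifolds has a Liouville structure with these ends, in the given homotopy class.
\item \cite[Theorem 2]{CPP} Let $N$ and $Y$ be contact manifolds with $N$ closed and $\dim Y=\dim N+2\geq5$. Every formal isocontact embedding $N\to Y$ is homotopic through formal isocontact embeddings to an isocontact embedding.
\item \cite{GirouxICM,HH} Every closed connected contact manifold of dimension at least $3$ is the contact open book of a Weinstein domain $(P,\lambda)$ with connected boundary and a symplectomorphism $\phi$. We may assume that $\phi^*\lambda-\lambda=dg$, with $\phi$ and $g$ supported in $\Int P$.
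\end{enumerate}
\end{theorem}

In (d), a formal isocontact embedding is an embedding together with a homotopy of its differential, through monomorphisms, to a map which respects the contact hyperplanes and their conformal symplectic structures.

We also use handle trading \cite{Wall}. A simply connected cobordism of dimension $d+1\geq5$ with nonempty connected ends, which is a product along its side boundary, can be built on one end without handles of index $0$ or $1$. It is then built on the other end with handles of index at most $d-1$.

\subsection{Convex hypersurfaces}\label{convexsec}

A closed hypersurface is \textbf{convex} if it is transverse to a contact vector field. Each of its neighborhoods then contains a copy of $\Sigma\times\R$ with an $\R$-invariant contact structure \cite{Giroux}. The contact germ along any closed co-oriented hypersurface is determined by the restriction of the contact form, up to a positive factor; see \cite{HH} and \cite[Section 2]{Breen}.

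Let $R_\pm$ be Liouville domains inducing the same contact form on a common boundary $\Gamma$. Put
$$
\Sigma(R_+,R_-)=(R_+\times\{1\})\cup(\Gamma\times[-1,1])\cup(R_-\times\{-1\}).
$$
Let $q$ be the second coordinate and $\lambda$ the form pulled back from the first. Then $\lambda+q\,dp$ is an invariant contact form on $\Sigma(R_+,R_-)\times\R_p$, and every closed convex hypersurface has a germ of this kind. The contact form
\begin{equation}\label{radial}
\lambda+\tfrac12(q\,dp-p\,dq)
\end{equation}
has the same restriction to $\{p=0\}$, so it defines the same germ.

Call two convex hypersurfaces \textbf{equivalent} by a diffeomorphism if this diffeomorphism makes their invariant contact forms homotopic through invariant contact forms. By Gray's theorem, the first can then be isotoped in its own neighborhood so that it acquires the germ of the second. For example, the boundary of the \textbf{contact handlebody} $(P\times[-1,1],\lambda+dq)$ has invariant form $\lambda+dq+q\,dp$. The forms $\lambda+a\,dq+q\,dp$ with $0\leq a\leq1$ show that it is equivalent to $\Sigma(P,P)$.

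\begin{theorem}[{\cite[Sections 1.2 and 1.3]{HH}}]\label{HHthm}\leavevmode
\begin{enumerate}[(a)]
\item Every closed co-oriented hypersurface in a contact manifold is isotopic to a convex hypersurface for which $R_\pm$ are Weinstein.
\item Let $B^{2n-1}$ be a compact contact manifold with such a boundary $\Sigma=\Sigma(R_+,R_-)$. Then $B$ is obtained from a collar of $\Sigma$ by attaching contact handles of index at most $n-1$, and then gluing in a contact handlebody $P\times[-1,1]$ with $P$ Weinstein.
\end{enumerate}
\end{theorem}

Part (b) is the existence of a partial open book, read from the boundary inward; see also \cite{Sackel} for contact handles. The handles in (b) form a product $K\times[-1,1]$, where $K$ is a Weinstein cobordism with negative end $\Gamma$, and they add $K$ to both $R_+$ and $R_-$. Thus the gluing map in (b) is an equivalence
\begin{equation}\label{double}
\Sigma(R_+\cup K,R_-\cup K)\simeq\Sigma(P,P).
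\end{equation}

\subsection{Liouville forms with poles}

A \textbf{divisor} in a compact manifold $W$ is a list $D_1,\dots,D_m$ of neat codimension two submanifolds with compatible product neighborhoods $D_i\times\Delta_i$, where $\Delta_i\subset\C$ is a disk with coordinate $z_i=r_ie^{\sqrt{-1}\theta_i}$. Compatibility means that the projections onto the $D_i$ commute, and that the projection onto $D_i$ preserves $z_j$ for $j\neq i$. Each \textbf{stratum} $D_I=\bigcap_{i\in I}D_i$ then has a neighborhood $D_I\times\prod_{i\in I}\Delta_i$. We count $W=D_\emptyset$ as a stratum, and we shrink the disks freely.

A function, map or vector field is \textbf{basic} if near each $D_i$ it comes from the factor $D_i$. Every open cover has a basic partition of unity. Every map from $W$ is homotopic to a basic one, by collapsing small normal disks.

\begin{definition}
A \textbf{Liouville cobordism with poles} is a cobordism $W$ with a divisor disjoint from $\partial_-W$, and a $1$-form $\lambda$ on the complement of the divisor, such that:
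\begin{enumerate}[(i)]
\item near each stratum, $\lambda=\lambda_I+\sum_{i\in I}(r_i^2-\tau_i)\,d\theta_i$, where $\lambda_I$ comes from $D_I$ and the $\tau_i>0$ are constants;
\item the smooth extension of $d\lambda$ to $W$ is symplectic;
\item $Z$ points inward along $\partial_-W$, and outward along $\partial_+W$ wherever it is defined.
\end{enumerate}
Domains and handles with poles are defined in the same way.
\end{definition}

The strata $D_I$ with $I\neq\emptyset$ are again Liouville domains with poles, except that they may be closed. If $f$ is basic, then $Zf$ extends to a smooth basic function. We round corners using basic defining functions, which preserves this structure.

\section{Proof of Theorem \ref{main}}\label{proof}

We first explain how to remove poles, then how to produce them, and finally we attach the handles.

\subsection{Removing poles}

The normal disk $\Delta$ of a pole will be replaced by the following surfaces.

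\begin{lemma}\label{surfaces}
For each $k\geq1$ there is a loop of embedded surfaces $F_t\subset\Delta\times(-1,1)$, $t\in S^1$, which equal $\Delta\times\{0\}$ outside $k$ disjoint balls and have genus two inside each ball, with the following properties. Let $E_k\to S^1$ be the bundle with fibers $F_t$, and let $\psi$ denote the monodromy of the loop.
\begin{enumerate}[(a)]
\item The fundamental group of either side of $F_0$, based on $\partial\Delta\times\{0\}$, is killed by the relations $x=\psi(x)$.
\item $H_1(E_k;\Z)\cong\Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the open book of $S^3$ whose binding is a trefoil. Its page $T$ is a punctured torus; let $\phi$ be its monodromy. Take a flow $\phi_t$ which turns the pages through the angle $2\pi t$ and is a rigid rotation near the binding. The union of two opposite pages is a surface of genus two preserved by $\phi_1$. Both of its sides are homotopy equivalent to $T$, and $\phi_1$ acts on them as $\phi$.

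Delete a small invariant ball centered on the binding. Identify the rest with the unit ball so that, near the boundary, the surface is planar and $\phi_t$ is a rotation $\rho_t$ through the angle $2\pi t$. The isotopy $\rho_t^{-1}\phi_t$ is the identity near the boundary and ends at $\phi_1$. It therefore moves the surface in a loop. Place a copy of this loop in each of the $k$ balls.

The fundamental group of either side is a free product of $k$ copies of $\pi_1(T)$. The quotient of $\pi_1(T)$ by the relations $x=\phi(x)$ is $\pi_1(S^3)=1$, which proves (a). It also follows that $\phi-1$ is invertible on $H_1(T)$. Hence $\psi-1$ is invertible on $H_1(F_0)=H_1(T)^{2k}$, which proves (b).
\end{proof}

We call the parts of $F_t$ inside the balls its \textbf{blocks}. Given a basic map $t:D_1\to S^1$, we can replace $D_1\times\Delta$ by $t^*E_k$. This modifies each other $D_j$ in the same way along $D_1\cap D_j$, and the modified $D_2,\dots,D_m$ again form a divisor.

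On a symplectic manifold of dimension $2l$, define $\diver\beta$ for a $1$-form $\beta$, and the Poisson bracket, by
$$
l\,d\beta\wedge\omega^{l-1}=(\diver\beta)\,\omega^l,\qquad\{f,g\}=\diver(f\,dg).
$$

\begin{lemma}\label{brackets}
Let $D$ be a Liouville domain with poles in which every component of every stratum has nonempty boundary. Fix an open cover of $D$. Then there are basic functions $f_1,g_1,\dots,f_k,g_k$ such that each pair $f_i,g_i$ is supported in one member of the cover, $Zf_i=f_i$ and $Zg_i=g_i$ along $\partial D$, and $\sum_i\{f_i,g_i\}>0$ on $D$.
\end{lemma}

\begin{proof}
Suppose not. The sums in question form a vector space, so by the Hahn-Banach theorem some probability measure $\nu$ on $D$ annihilates all of them. Decompose $D$ into the components of the sets $D_I\setminus\bigcup_{j\notin I}D_j$. Let $M$ be such a component with $\nu(M)>0$, of the largest possible dimension $2l$. It has nonempty boundary, so $l\geq1$.

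Let $f,g$ be functions on $M$ with compact supports in one member of the cover, which satisfy $Zf=f$ and $Zg=g$ along $\partial M$. We claim that
\begin{equation}\label{annihilate}
\int_M\{f,g\}\,d\nu=0.
\end{equation}
Let $\chi$ be a product of cutoff functions of the coordinates normal to $M$, each equal to $1$ near $0$ and with small support. Choose a basic function $u$ with $u=0$ and $Zu=1$ along $\partial D$. Then $\tilde f=(\chi-u\,Z\chi)f$ is a basic function on $D$ with $Z\tilde f=\tilde f$ along $\partial D$. Define $\tilde g$ likewise. The bracket $\{\tilde f,\tilde g\}$ equals $\{f,g\}$ on $M$. The rest of its support lies in pieces of larger dimension, which have measure zero. This proves \eqref{annihilate}.

Every $1$-form $\beta$ with compact support in $\Int M$ is a finite sum of such forms $f\,dg$, so $\int\diver\beta\,d\nu=0$. Since $\Int M$ is connected, $\nu=c\,\omega^l$ there for a constant $c\geq0$.

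Now let $\eta\geq0$ be a compactly supported function on $\partial M$. Near its support write $\lambda=s\alpha$ with $s\leq1$, where $\alpha$ is the contact form on $\partial M=\{s=1\}$. We can write $\eta\alpha=\sum_j(a_j\,db_j-b_j\,da_j)$ for pairs $a_j,b_j$ with small supports. Indeed, if $e=1$ near the support of $ab$, then
$$
2a\,db=(a\,db-b\,da)+(e\,d(ab)-ab\,de).
$$
Let $w(s)$ equal $s$ near $s=1$ and be supported close to $s=1$. The functions $f_j=wa_j$ and $g_j=wb_j$ are allowed in \eqref{annihilate}, and $\sum_j(f_j\,dg_j-g_j\,df_j)=w^2\eta\alpha$. Along $\partial M$ we have $\diver(w^2\eta\alpha)=(l+1)\eta$. By Stokes' theorem,
$$
0=\int_M\diver(w^2\eta\alpha)\,d\nu=c\,l\int_{\partial M}\eta\,\alpha\wedge d\alpha^{l-1}+(l+1)\int_{\partial M}\eta\,d\nu.
$$
As $\eta$ is arbitrary, $c=0$ and $\nu(\partial M)=0$. This contradicts $\nu(M)>0$.
\end{proof}

\begin{proposition}\label{onepole}
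Let $(W,\lambda)$ be a Liouville cobordism with poles $D_1,\dots,D_m$. Suppose that every component of every stratum contained in $D=D_1$ has nonempty boundary, and let $t:D\to S^1$ be basic. Then for some $k$ the manifold $(W\setminus(D\times\Delta))\cup t^*E_k$ is a Liouville cobordism whose only poles are the modified $D_2,\dots,D_m$.

The new form equals $\lambda$ outside $t^*E_k$. On $t^*E_k$ its almost complex structure is homotopic, relative to $D\times\partial\Delta$, to the sum of $TD$ and the oriented vertical plane bundle $T^v$.
\end{proposition}

\begin{proof}\leavevmode
\step{Step 1: Defining a form on the surface bundle}

Write $\lambda_D$ for the form on $D$, $\omega=d\lambda_D$ and $\dim D=2l$. Choose $f_i,g_i$, $1\leq i\leq k$, as in Lemma \ref{brackets}, with each pair supported in the preimage under $t$ of an open arc $O_i\subsetneq S^1$. Over $O_i$, trivialize the bundle formed by the $i$-th blocks of $E_k$. Choose closed $1$-forms $a_i,b_i$, compactly supported in the interior of this block, with $\int a_i\wedge b_i=-1$. We regard them as closed forms on $E_k|_{O_i}$.

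Normalize $\Delta$ to be the unit disk in Lemma \ref{surfaces}, and let $\zeta=(r^2-2)\,d\theta$ near the boundary of the fiber. Thus $d\zeta>0$ and $\int_{\partial F_t}\zeta<0$. Let $\sigma\geq0$ be a $2$-form of integral $1$ supported in the interior of the fiber, away from the blocks. By Stokes' theorem on the fibers and a partition of unity on $S^1$, we can choose:
\begin{itemize}
\item a $1$-form $B_0$ on $E_k$, equal to $\zeta$ near the boundary, and a constant $c$, such that $dB_0+c\sigma>0$ on the fibers;
\item $1$-forms $c_i$ on $E_k|_{O_i}$, vanishing near the boundary, such that $dc_i=a_i\wedge b_i+\sigma$ on the fibers.
\end{itemize}
Rescale the $f_i$ so that $\sum_i\{f_i,g_i\}\geq c$. On $t^*E_k$ define
$$
A=\sum_i(f_ia_i+g_ib_i),\qquad B=B_0+\sum_i\{f_i,g_i\}\,c_i,\qquad\lambda_\ve=\lambda_D+\ve A+\ve^2B.
$$
All functions on $D$ used here are basic. Hence near each stratum of $D$, the form $\lambda_\ve$ is the sum of the corresponding form over that stratum and the standard terms $(r_j^2-\tau_j)\,d\theta_j$.

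\step{Step 2: Checking that $d\lambda_\ve$ is symplectic}

We have $\omega^l\wedge dA=0$. Since the blocks are disjoint, $dA\wedge dA=-2\sum_idf_i\wedge dg_i\wedge a_i\wedge b_i$. Therefore
\begin{equation}\label{volume}
(d\lambda_\ve)^{l+1}=(l+1)\,\ve^2\,\omega^l\wedge\Big(dB-\sum_i\{f_i,g_i\}\,a_i\wedge b_i\Big)+O(\ve^3).
\end{equation}
On the fibers the form in parentheses equals $dB_0+\sum_i\{f_i,g_i\}\,\sigma$, which is positive. So $d\lambda_\ve$ is symplectic for small $\ve$. Its restriction to a fixed horizontal distribution tends to $\omega$, and by \eqref{volume} the symplectic complement is isomorphic to $T^v$ as an oriented bundle. This gives the stated almost complex structure.

\step{Step 3: Checking convexity over $\partial D$}

Choose a connection on $E_k$ which, in the $i$-th block, is the product connection over the image of the supports of $f_i$ and $g_i$. Let $\tilde Z$ be the horizontal lift of the Liouville field of $D$. At points over $\partial D$,
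$$
i_{\tilde Z}dA=\sum_i\big((Zf_i)a_i+(Zg_i)b_i\big)=A.
$$
Hence $\lambda_\ve=i_{\tilde Z}d\lambda_\ve+O(\ve^2)$ there. The restriction of $(d\lambda_\ve)^l$ to this boundary face is $O(\ve)$, because $\omega^l$ vanishes on $\partial D$. So on this face
$$
\lambda_\ve\wedge(d\lambda_\ve)^l=\frac1{l+1}\,i_{\tilde Z}(d\lambda_\ve)^{l+1}+O(\ve^3).
$$
By \eqref{volume} this is positive for small $\ve$, uniformly over compact sets which avoid the other poles. Equivalently, the Liouville field points outward there.

Near the other poles, the product structure from Step 1 reduces the question to the same one over a smaller stratum, where the same computation applies. Finitely many compact sets in the various strata suffice, so one $\ve$ works everywhere. Fix it.

\step{Step 4: Gluing}

Near the boundary of the fibers, $\lambda_\ve=\lambda_D+\ve^2\zeta$. Delete $k'$ disks from the normal disk $\Delta$ of $D$ in $W$. On what remains we want a form $\mu$ with $d\mu>0$, equal to $(r_1^2-\tau_1)\,d\theta_1$ near $\partial\Delta$ and matching $\ve^2\zeta$ along each hole. The only condition is that the total area
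$$
\int_{\partial\Delta}(r_1^2-\tau_1)\,d\theta_1-k'\ve^2\int_{\partial F_t}\zeta
$$
be positive, and this holds for large $k'$. Use $\lambda_D+\mu$ on this region, and fill each hole with a copy of $(t^*E_k,\lambda_\ve)$. The union is $t^*E_{kk'}$.
\end{proof}

The next proposition controls the topology which this process adds.

\begin{proposition}\label{allpoles}
Let $n\geq3$, and let $X$ be a compact simply connected manifold of dimension $d\in\{2n-2,2n-1\}$. Let $D_1,\dots,D_m$, $m\geq2$, be a divisor in $\Int X$ such that:
\begin{enumerate}[(i)]
\item each $D_j$ is connected and null-homologous in $X$;
\item $H^1(D_j;\Z)\neq0$ for $j<m$;
\item some component of $D_1\cap D_m$ maps trivially to $\pi_1(D_1)$.
\end{enumerate}
Suppose that $W=W_0\cup(X\times D^{2n-d})$, attached along $\partial X\times D^{2n-d}\subset\partial_+W_0$, is a Liouville cobordism with poles along the product divisor $D_j\times D^{2n-d}$. Then $W$ is obtained by attaching smooth handles of index at most $d-1$ to a Liouville cobordism $W'$ without poles. The cobordism $W'$ has the same negative end as $W$, and its U-structure is homotopic to the restriction of that of $W$.
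\end{proposition}

\begin{proof}\leavevmode
\step{Step 1: Constructing $W'$}

Put $X_0=X$. We obtain $X_j$ from $X_{j-1}$ by replacing $D_j\times\Delta$ with $t_j^*E_k$, where $k$ is given by Proposition \ref{onepole}. We keep the names $D_i$ for the modified submanifolds. The hypothesis of Proposition \ref{onepole} holds because of the factor $D^{2n-d}$.

We choose the basic map $t_j:D_j\to S^1$ to be surjective on $\pi_1$, and we must check that this is possible. By construction $X_j$ is a hypersurface in $X_{j-1}\times(-1,1)$, and the new $D_i$ is the preimage of the old one under the projection $X_j\to X_{j-1}$. Paths can be pushed off a submanifold of codimension two. So the new $D_i$ is connected and its fundamental group surjects onto that of the old one. Thus the condition $H^1(D_i;\Z)\neq0$ persists.

For $D_m$ this condition holds after the first modification. Indeed, by (iii) the bundle $t_1^*E_k$ is trivial over a component of $D_1\cap D_m$. The new $D_m$ therefore maps to the closed surface $F_0/\partial F_0$, surjectively on $\pi_1$.

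Set $W'=W_0\cup(X_m\times D^{2n-d})$.

\step{Step 2: Counting handles}

Using nested tubular neighborhoods, regard each $X_j$ as a hypersurface in $X\times[-1,1]$. We claim that both of its sides are simply connected. This holds for $j=0$. Up to homotopy, a side of $X_j$ is the corresponding side of $X_{j-1}$ with a bundle over $D_j$ attached along a section. The fiber of this bundle is a side of $F_0$. By van Kampen's theorem, the fundamental group is generated by that of one fiber.

Choose a loop $\gamma$ in $D_j$ with $t_j(\gamma)=1$. Conjugation by $\gamma$ acts on the group of the fiber as $\psi$. But $\gamma$ is contractible in the side of $X_{j-1}$. Hence $x=\psi(x)$ for all $x$ in this group, and Lemma \ref{surfaces}(a) proves the claim.

By handle trading, $X\times[-1,1]$ is obtained from a tubular neighborhood of $X_m$ by attaching handles of index at most $d-1$. Multiplying by $D^{2n-d-1}$ gives the same statement for $W$ and $W'$.

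\step{Step 3: Comparing U-structures}

We compare the U-structure on $X_j$ given by Proposition \ref{onepole} with the one induced from $X_{j-1}\times(-1,1)$. They agree outside $t_j^*E_k$. On $t_j^*E_k$ they are the sums of the U-structure of $D_j$ with $T^v$ and with $T\Delta$, respectively. These two planes are stably identified by $T^v\oplus\R=T\Delta\oplus\R$. So the difference is pulled back from a map $E_k/\partial E_k\to SO/U$.

Since $E_k$ has dimension three, such maps are classified by $H^2(E_k,\partial E_k;\Z)$. This group is $\Z$ by Lemma \ref{surfaces}(b), and it is generated by the pullback of the generator for $\Delta/\partial\Delta=S^2$. The difference therefore factors as $X_j\to X_{j-1}\to S^2\to SO/U$, where the middle map collapses the complement of $D_j\times\Delta$ and projects to $\Delta$.

Every map $S^2\to SO/U$ extends over $\C P^\infty$. For a generator, an extension is given by the difference of the complex structures $L\oplus\C$ and $\bar L\oplus\bar\C$, with $L$ the tautological bundle. Finally, the map $X_{j-1}\to\C P^\infty$ classifies the class dual to $D_j$. This class is pulled back from $H^2(X,\partial X;\Z)$, where it vanishes by (i). So the difference is null-homotopic relative to $\partial X$.
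\end{proof}

\subsection{Collars with poles}

With poles, the direction of the Liouville field can be reversed inside a collar.

\begin{proposition}\label{collar}
Let $N$ be a closed connected contact manifold of dimension $2m-1$. There is a Liouville cobordism with poles $C(N)$, diffeomorphic to $N\times[0,1]$ and with negative end $N$, and a basic function $h\leq1$ on $C(N)$, such that:
\begin{enumerate}[(a)]
\item $h$ is a negative constant near $N$, and $h^{-1}(1)$ is the positive end;
\item $Zh<0$ on $h^{-1}(0)$, and the restriction of $h$ to any stratum has no critical points in $\{h\geq0\}$;
\item the poles $D_1,\dots,D_m$ are connected, $\pi_1(D_j)\to\pi_1(C(N))$ is onto for $j<m$, and $D_m$ is a disk of dimension $2m-2$;
\item if $m\geq2$, each $D_j$ has nonempty boundary, and $D_1\cap D_m$ is a disk of dimension $2m-4$.
\end{enumerate}
\end{proposition}

By (b) and a basic partition of unity, there is a basic vector field $v$ with $vh=1$ near $\{h\geq0\}$. Its flow identifies this set, together with its divisor, with the product of a level set and an interval.

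\begin{proof}\leavevmode
\step{Step 1: The circle}

Let $S$ be the disk $\{r\leq2\}$ with the form $(r^2-1)\,d\theta$, which has a pole at $0$. Add an exact form supported in $\{0<r<\frac14\}$, so that the resulting form $\mu$ is the standard radial form on some small disk $d$ there. Let $h_S$ be a nondecreasing function of $r$ which is a negative constant for $r\leq\frac14$, has positive derivative for $r\geq\frac13$, and takes the values $0$ at $r=\frac12$ and $1$ at $r=2$. Then $C(S^1)=S\setminus\Int d$ and $h_S$ have the required properties.

\step{Step 2: The inductive construction}

For $m\geq2$, choose an open book $(P,\phi)$ for $N$ as in Theorem \ref{quoted}(e). Let $P^+=P\cup C(\partial P)$, with form $\lambda$. Extend the function on $C(\partial P)$ by a constant to a function $h_P$ on $P^+$.

Give $P^+\times S$ the form $\lambda+\kappa\mu$, where $\kappa$ is a large constant, and delete the interior of $P\times d$. Cut along the preimage of an arc from $\partial d$ to $\partial S$ which misses $0$, and reglue by $\phi$. The forms match after adding $d(\rho g)$, where $\rho$ is a function on a strip beside the arc which goes from $0$ to $1$. This changes nothing over $C(\partial P)$ or near $P^+\times\{0\}$. It does not change the symplectic form, and it changes the $S$-component of the Liouville field by $O(1/\kappa)$.

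For large $\kappa$ the Liouville field therefore points away from the deleted region. The boundary of that region is the union of $\partial P\times d$ and the mapping torus of $\phi$, with the usual contact form of an open book. So it is $N$.

Put $h=\max_\delta(h_P,h_S)$ for small $\delta$, and let $C(N)=\{h\leq1\}$. This is a collar of $N$, because $C(\partial P)$ and $S\setminus\Int d$ are collars. At each point, $dh$ is a convex combination of $dh_P$ and $dh_S$, and a function has positive weight only if its value is within $2\delta$ of $h$. Hence $Zh<0$ on $h^{-1}(0)$ and $Zh>0$ on $h^{-1}(1)$. Each stratum is locally a product of a stratum of $P^+$ with $S$ or with $\{0\}$. In the second case $h=h_P$ on its intersection with $\{h\geq0\}$. This proves (a) and (b).

\step{Step 3: The poles}

Let $D_1',\dots,D_{m-1}'$ be the poles of $C(\partial P)$. Up to rounding corners, those of $C(N)$ are
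$$
D_1=P^+\times\{0\},\qquad D_{j+1}=D_j'\times S.
$$
All assertions except the one about $\pi_1$ follow at once by induction. The fundamental group of a page surjects onto $\pi_1(N)$, which settles $D_1$. If $2\leq j<m$, then $P$ is a Weinstein domain of dimension at least $4$. So each of the maps $\pi_1(D_{j-1}')\to\pi_1(\partial P)\to\pi_1(P)\to\pi_1(N)$ is onto.
\end{proof}

\subsection{Attaching the handles}

A handle whose negative face can be made arbitrarily thin around a contact submanifold of codimension two can be attached anywhere.

\begin{lemma}\label{thin}
Let $(N,\alpha)$ be a closed connected contact manifold of dimension $2n-3\geq3$. Suppose that $G$ carries a smooth family, indexed by $\ve>0$, of structures of a Liouville handle, possibly with poles, whose negative face is $(N\times D^2_\ve,\alpha+r^2d\theta)$. Let $W_0$ be a Liouville cobordism, and let $W=W_0\cup G$ be formed using a smooth embedding of this face in $\partial_+W_0$. Suppose that a U-structure on $W$ restricts, up to homotopy, to those of $W_0$ and $G$. Then for small $\ve$ the handle can be attached to $W_0$ so as to give $W$ with this U-structure.
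\end{lemma}

\begin{proof}
We may assume that the U-structure equals the given ones on $W_0$ and $G$, and passes from one to the other across a collar $N\times D^2\times[0,1]$. Since $\dim N=2n-3$, this passage can be taken to be a path of almost contact structures on $N\times D^2$. Trivializing the path by bundle automorphisms makes $N\times\{0\}\to\partial_+W_0$ a formal isocontact embedding with trivialized normal bundle.

Apply Theorem \ref{quoted}(d), and carry the trivialization along the homotopy. The neighborhood theorem for contact submanifolds extends the result to a contact embedding of $N\times D^2_\ve$ for some $\ve>0$. This embedding is isotopic to the original attaching map, compatibly with the formal data.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose an ordered handle decomposition of $W$ relative to $\partial_-W$ without handles of index $2n$. We attach one handle $H=D^k\times D^{2n-k}$ at a time to a Liouville cobordism $W_0$, given an extension of the U-structure of $W_0$ over $H$. We show that $W_0\cup H$ is a Liouville cobordism with the same negative end. For $k\leq2n-2$ we realize the given extension up to homotopy, and for $k=2n-1$ we realize some extension. By Section \ref{background}, this proves the theorem.

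\step{Step 1: Handles of index at most $2n-3$}

For $k\leq n$ use Theorem \ref{quoted}(a). For $n<k\leq2n-3$, let $C$ be $D^k\times S^{2n-2-k}$ minus an open ball. It is a cobordism from $N=S^{k-1}\times S^{2n-2-k}$ to a sphere, with a single handle of index $k$. Using the standard embedding $S^{2n-2-k}\times D^2\subset D^{2n-k}$, we get
$$
W_0\cup H\cong W_0\cup_{N\times D^2}(C\times D^2).
$$
The U-structure on $C\times D^2$ comes from an almost complex structure on $C$, because $C$ is connected with nonempty boundary. By Theorem \ref{quoted}(b) and (c), it is realized by a Liouville structure on $C$ with overtwisted ends. Apply Lemma \ref{thin} to $C\times D^2_\ve$.

\step{Step 2: Handles of index $2n-2$}

Let $B=S^1\times D^{2n-3}$, with its subcritical Weinstein structure. Put $N=\partial B$, $C=C(N)$ and $V=\{h\geq0\}\subset C$. Let $S'$ be a Liouville disk whose interior contains two disjoint standard disks $d_1,d_2$. Consider
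$$
G=(C\times d_1)\cup(V\times S')\cup\big((B\cup C)\times d_2\big)\ \subset\ (B\cup C)\times S'.
$$
The Liouville field points out of $V$ along both of its boundary components. Hence $G$ is a Liouville handle with poles, and its negative face is $N\times d_1$. This face becomes arbitrarily thin when we rescale the form on $S'$.

For small $\delta$, the part of $G$ over $\{h\geq-\delta\}\cong N\times[-\delta,1]$ is the product of $N$ with
$$
([0,1]\times S')\cup\big([-\delta,0]\times(d_1\cup d_2)\big).
$$
This is a solid cylinder with ends $\{-\delta\}\times d_i$. Therefore $G\cong B'\times D^2$, where $B'$ is obtained by gluing $C$ to $B\cup C$ along their positive ends. The manifold $B'$ is diffeomorphic to $B$. The poles of $G$ are the products of $D^2$ with the doubles of the poles of $C$.

Embed $B'$ in $X=D^{2n-2}$ as a tubular neighborhood of an unknotted circle, and choose the identification of $G$ with $B'\times D^2\subset H$ to preserve orientation. The complement of $B'$ is a collar of $\partial X$ with one handle of index $2n-4$. So $W_0\cup H$ is obtained from $W_0$ by attaching a handle of index $2n-4$ and then $G$. Attach the first by Step 1. Since $G\simeq S^1$, it has only one U-structure with the given orientation, so Lemma \ref{thin} attaches $G$. We obtain a Liouville form with poles on $W_0\cup H$, with the given U-structure.

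The hypotheses of Proposition \ref{allpoles} follow from Proposition \ref{collar}(c) and (d), with $m=n-1\geq2$. For (i), the doubles are connected and $X$ is a disk. For (ii), the double of $D_j$ retracts onto $D_j$, whose fundamental group surjects onto $\pi_1(N)=\Z$ when $j<m$. For (iii), the first and last doubles meet in $S^{2n-6}$, whose components are simply connected. Thus $W_0\cup H$ is obtained from a Liouville cobordism by attaching handles of index at most $2n-3$, over which the U-structure extends. Step 1 completes this case.

\step{Step 3: An auxiliary domain}

We need a simply connected Liouville domain $Q^{2n-2}$ with $\partial Q$ connected and $H^1(\partial Q;\Z)\neq0$. We also require an embedding $Q\times D^2\subset\C^n$, respecting U-structures, as a regular neighborhood of a complex of codimension four. The boundary and the complement of $Q\times D^2$ are then simply connected.

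For $n\geq4$ take $Q=S^{2n-4}\times D^2\subset\C^{n-1}$. This is a Liouville domain by Step 2, applied in dimension $2n-2$. For $n=3$ take the Milnor fiber of $x^3+y^3+z^3$. Its boundary is a circle bundle over a torus, and $Q\times D^2$ is a tubular neighborhood of it in $\C^3$.

\step{Step 4: Turning the attaching sphere of a $(2n-1)$-handle into a double}

Now let $H=D^{2n-1}\times[-1,1]$. By Theorem \ref{HHthm}(a), we may assume that the attaching sphere is a convex hypersurface $\Sigma=\Sigma(R_+,R_-)$ in $\partial_+W_0$, with $R_\pm$ Weinstein. Regard its contact germ as a germ along the boundary of the core $D^{2n-1}$. The U-structure extends over the core, so the germ extends to an almost contact structure on it. By Theorem \ref{quoted}(b) it extends to a contact structure. Theorem \ref{HHthm}(b) gives
\begin{equation}\label{core}
D^{2n-1}=X_0\cup(P\times[-1,1]),
\end{equation}
where $X_0$ is a collar of $\Sigma$ with $K\times[-1,1]$ attached, and the gluing map is an equivalence \eqref{double}. The disk is obtained from $P\times[-1,1]$ by handles of index at least $n$, so $P$ is connected. So is $\partial P$, since $\dim P\geq4$.

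Use the model \eqref{radial} near $\Sigma$ in $\partial_+W_0$. For a thin rectangle $\Pi=\{|q|\leq\frac12,\ |p|\leq\delta\}$, attach the Liouville handle $K\times\Pi$ along $\Gamma\times\Pi$. The result $W_1$ is diffeomorphic to $W_0\cup(X_0\times[-1,1])$. The hypersurface $\{p=0\}$ in $\partial_+W_1$ corresponds to the inner boundary of $X_0$. Up to a positive factor, its induced form is that of $\Sigma(R_+\cup K,R_-\cup K)$. By \eqref{double}, after an isotopy it has a neighborhood
\begin{equation}\label{face}
\Big(\partial(P\times[-1,1])\times[-\ve,\ve],\ \lambda+\tfrac12(q\,dp-p\,dq)\Big)
\end{equation}
for some small $\ve>0$, with the parametrization given by \eqref{core}.

\step{Step 5: A handle with poles on the double}

Let $P'$ be the boundary connected sum of $P$ and $Q$, with $P\subset\Int P'$. Put $N=\partial P'$ and $P^+=P'\cup C(N)$. Then $N$ is connected and $H^1(N;\Z)\neq0$. Let $h_P$ be the function on $C(N)$, extended by a constant over $P'$.

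On the disk $S=\{r^2\leq1+\ve\}$ use the coordinates $p=r^2-1$ and $q=-\theta\in\R/2\pi\Z$. Choose a function $f(q)$ with $f'<1$ and $f(q)=q/2$ for $|q|\leq2$. Let
$$
\mu=(r^2-1)\,d\theta+d(pf),
$$
where the function $pf$ is cut off to vanish near the pole $0$. On the annulus $\{|p|\leq\ve\}$ the Liouville field is $f\,\partial_q+(1-f')\,p\,\partial_p$, so it points out of this annulus. Where also $|q|\leq2$, we have $\mu=\frac12(q\,dp-p\,dq)$. Let $h_S$ equal $(p+\ve)/2\ve$ near the annulus, be negative elsewhere, and be constant near $0$.

On $P^+\times S$, with the product form, put $h=\max_\delta(h_P,h_S)$ and
$$
G=\{0\leq h\leq1\}\ \setminus\ \big(\Int(P\times[-1,1]_q)\times[-\ve,\ve]_p\big).
$$
As in Step 2 of the proof of Proposition \ref{collar}, the Liouville field points out of $G$ along $h^{-1}(0)$ and $h^{-1}(1)$, and $h$ has no critical points on the strata of $G$. The field points into $G$ along the remaining face, which is exactly \eqref{face}. So we can attach $G$ to $W_1$.

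The flow of a basic vector field, chosen proportional to $\partial_p$ near the negative face, identifies $G$ and its divisor with a product $X_1\times[0,1]$. Here
$$
X_1=\partial(P^+\times S)\setminus\Int(P\times[-1,1]).
$$
Since $\partial(P\times S)$ is the double of $P\times[-1,1]$, the manifold $X_1$ is diffeomorphic relative to its boundary to $(P\times[-1,1])\,\#\,\partial(Q\times D^2)$. By \eqref{core},
$$
W_1\cup G\cong W_0\cup(X\times[-1,1]),\qquad X=D^{2n-1}\,\#\,\partial(Q\times D^2).
$$
The manifold $X$ is simply connected. If $D_1',\dots,D_{n-1}'$ are the poles of $C(N)$, the divisor in $X$ is
$$
D_1=\partial P^+\times\{0\}\cong N,\qquad D_{j+1}=\partial(D_j'\times S).
$$

We check the hypotheses of Proposition \ref{allpoles}. All the $D_j$ are connected. The first bounds a page $P^+\times\{\mathrm{pt}\}$ in $X_1$. The others lie in $(C(N)\times\partial S)\cup(\partial P^+\times S)$, which projects to $C(N)$ by a homotopy equivalence. The image of $D_{j+1}$ is $D_j'$, which has smaller dimension, so $D_{j+1}$ is null-homologous. This gives (i).

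For (ii), recall that $H^1(N;\Z)\neq0$. Moreover $D_{j+1}$ retracts onto $D_j'$, whose fundamental group surjects onto $\pi_1(N)$ for $j<n-1$. For (iii), $D_1\cap D_n$ is the sphere $\partial D_{n-1}'$. It bounds a disk in the collar $C(N)$, so it is null-homotopic in $D_1$.

By Proposition \ref{allpoles} and Steps 1 and 2, the manifold $W_2=W_0\cup(X\times[-1,1])$ is a Liouville cobordism without poles, with the U-structure of $W_1\cup G$.

\step{Step 6: Removing the auxiliary summand}

Embed $X$ in $H$ as the connected sum of the core with the hypersurface $\partial(Q\times D^2)$, placed in a small ball as in Step 3. We put $Q\times D^2$ on the side of $X$ toward which $h$ decreases. Both sides of $X$ are simply connected. By handle trading, $W_0\cup H$ is obtained from $W_2$ by attaching handles of index at most $2n-2$.

It remains to extend the U-structure of $W_2$. Compare it with the restriction of the given U-structure on $W_0\cup H$. They differ by a map from $X/\partial X\cong\partial(Q\times D^2)$ to $SO/U$. The symplectic form on $G$ is the restriction of the product form on $P^+\times S$. So on $\partial(Q\times D^2)$ minus a ball, both structures are induced from $Q\times D^2$. The difference therefore factors through a map of degree one to $S^{2n-1}$. It disappears if we change the U-structure on $H$ by the corresponding element of $\pi_{2n-1}(SO/U)$.

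Steps 1 and 2 now make $W_0\cup H$ a Liouville cobordism whose U-structure extends that of $W_0$. The handles of index $2n-1$ have disjoint attaching regions, so the change on $H$ does not affect the extension over the others. This completes the proof.
\end{proof}

\section{Applications}\label{applications}

We first return to convex hypersurfaces.

\begin{proof}[Proof of Corollary \ref{convexcor}]
A positive region is symplectic, hence almost complex. Conversely, an almost complex $W$ is a Liouville domain by Theorem \ref{main}. It is then the positive region of $\Sigma(W,W)$, which by \eqref{radial} is a convex hypersurface in the closed contact manifold $\partial(W\times D^2)$.

Now let $\Sigma$ be any closed convex hypersurface with positive region $W$. A hypersurface which is $C^1$-close to $\Sigma$ is a graph in the invariant neighborhood $\Sigma\times\R$. So it is convex, and its positive region $R_+$ is diffeomorphic to $W$. Suppose that its characteristic foliation is Morse-Smale. Let $L\subset R_+$ be the compact set of points whose forward trajectories never leave $R_+$. Then $L$ is the union of the stable manifolds of the zeros and closed orbits in $R_+$. These are all positive, so their stable manifolds have dimension at most $n$, by \cite{CE} for zeros and by \cite{Breen} for closed orbits. Hence $L$ has covering dimension at most $n$.

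On the other hand, $L$ is the intersection of the nested images of $R_+$ under the backward flow. Its \v{C}ech cohomology is therefore $H^*(W;\Z)$. So $H^k(W;\Z)=0$ for all $k>n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{examples}]
For (a) and (b), apply Theorem \ref{main} to each component, taking the whole boundary as the positive end.

For (c), embed a finite $2$-complex with the given fundamental group in $\R^{2n+1}$. The boundary of a regular neighborhood is a stably parallelizable closed $2n$-manifold with the same fundamental group. The complement of a ball in it is parallelizable, hence almost complex, and Theorem \ref{main} applies.
\end{proof}

A Weinstein domain of dimension at least six has connected boundary, with the same fundamental group as the domain. So neither the manifolds in (a), nor those in (c) with nontrivial fundamental group, admit any Weinstein structure.

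\end{document}
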